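\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb,amsthm,amsmath,bm,cite}
\usepackage[margin=2.6cm]{geometry}

\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\d{{\rm d}}
\def\ddt{\frac{\d}{\d t}}
\def\uu{\bm{u}}
\def\vv{\bm{v}}
\def\ww{\bm{w}}
\def\zz{\bm{z}}
\def\ps{\bm{\psi}}
\def\FF{\bm{F}}
\def\N{\mathcal{N}}
\def\HH{\mathcal{H}}
\def\TT{\mathcal{T}}
\def\e{\mathrm{e}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title[Uniqueness and stability for the Vaigant-Kazhikhov system]
{Uniqueness and stability for the Vaigant-Kazhikhov\\ compressible Navier-Stokes system}
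\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent
The Vaigant-Kazhikhov model describes a planar viscous gas with pressure $\rho^\gamma$, constant shear viscosity and second viscosity coefficient $\lambda=\rho^\beta$. On the torus, for $\gamma>1$ and $\beta>\frac43$, it is known to have global weak solutions for arbitrarily large data $0\leq \rho_0\in L^\infty$ and $\uu_0\in H^1$. We prove that these solutions are unique. The initial density may vanish and has no regularity besides boundedness. Uniqueness holds in the whole class of renormalized finite energy weak solutions, whose densities are not assumed to be bounded. We also prove H\"older continuous dependence on the data, the densities being compared in a transport distance weaker than the $L^1$ distance. As a consequence, solutions with rapidly oscillating initial densities converge at an algebraic rate.
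\end{abstract}

\maketitle

\section{Introduction}
\label{1}

\noindent
The state of a viscous barotropic gas is given by its density $\rho=\rho(x,t)\geq 0$ and its velocity $\uu=\uu(x,t)$. We consider periodic planar flows, so that $x\in\Omega=\mathbb{R}^2/\mathbb{Z}^2$. The balances of mass and momentum are
\begin{equation}
\label{system}
\begin{cases}
\partial_t\rho+\dv(\rho\uu)=0,\\
\partial_t(\rho\uu)+\dv(\rho\uu\otimes\uu)+\nabla P(\rho)
=\mu\Delta\uu+\nabla\big((\mu+\lambda(\rho))\dv\uu\big),
\end{cases}
\ \text{in }\Omega\times(0,T),
\end{equation}
with the initial conditions
\begin{equation}
\label{ic}
\rho(\cdot,0)=\rho_0,\quad (\rho\uu)(\cdot,0)=\rho_0\uu_0\quad\text{in }\Omega.
\end{equation}
The Vaigant-Kazhikhov (VK) model corresponds to the constitutive laws
\begin{equation}
\label{laws}
P(\rho)=\rho^\gamma,\qquad \mu=\text{const}>0,\qquad \lambda(\rho)=\rho^\beta.
\end{equation}
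It is the classical example of a multidimensional compressible model with a global regularity theory for large data without symmetry.

For $\beta>3$ and data away from vacuum, Vaigant and Kazhikhov \cite{VK} constructed global classical, strong and weak solutions (see also \cite{Per}). Jiu, Wang and Xin \cite{JWX} allowed vacuum, and Huang and Li \cite{HL} reached the range $\beta>\frac43$, $\gamma>1$. The whole plane and domains with slip boundary are treated in \cite{HL2,FLL}. In this theory the solution is unique when the initial density belongs to $W^{1,q}$ with $q>2$. When it is only bounded, as for two regions of different density in contact, a global weak solution is obtained by compactness. To our knowledge, its uniqueness has been open since \cite{VK}, even in the absence of vacuum.

Much more is known when $\lambda$ is constant. The weak-strong uniqueness theorems of \cite{Ger,FJN} require Sobolev regularity of one of the densities. For solutions with discontinuous density of the type introduced in \cite{Hoff95}, uniqueness was proved for a linear pressure law by Hoff \cite{Hoff06} and by Danchin and Mucha \cite{DM}, and under striated regularity in \cite{DFP,LZ}. Nonlinear pressure laws with merely bounded densities have recently been treated by Pescatore and Violini \cite{PV}; see also the preprints \cite{P3,P2}, and \cite{Sz} for the compressible Stokes system. As far as we are aware, these results for rough densities all concern constant viscosities. For density dependent viscosities, Zodji \cite{Z} obtained well-posedness when the density is H\"older continuous on both sides of a regular interface.

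A variable $\lambda$ puts the rough density in the principal part of the momentum equation. The energy estimate for the difference of two solutions then contains the term
\begin{equation}
\label{mismatch}
\int_\Omega\big(\lambda(\rho_1)-\lambda(\rho_2)\big)\dv\uu_2\,\dv(\uu_1-\uu_2)\,\d x .
\end{equation}
If a jump is displaced by $\varepsilon$, the first factor has size $\varepsilon$ in $H^{-1}$, but size $\sqrt\varepsilon$ in $L^2$. Nor can its $H^{-1}$ norm be used in \eqref{mismatch}, since both remaining factors are discontinuous.

Our purpose is to overcome this obstruction. For $\beta>\frac43$, $\gamma>1$ and data $0\leq\rho_0\in L^\infty(\Omega)$, $\uu_0\in H^1(\Omega)$ of any size, we prove the following on every time interval (Theorem \ref{main} and Proposition \ref{osc}).
\begin{itemize}
\item[$1.$] There is exactly one renormalized finite energy weak solution. In particular, every such solution has bounded density.
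\item[$2.$] For positive times, the material derivative of its effective viscous flux belongs to $L^2_tH^1_x$, although the density has no regularity and may vanish.
\item[$3.$] The solution depends on the data in a H\"older continuous way.
\item[$4.$] Solutions issued from periodically oscillating densities converge at an algebraic rate as the period tends to zero.
\end{itemize}

Our approach resembles in part the strategy used by Giorgini, Miranville and Temam \cite{GMT} for the Navier-Stokes-Cahn-Hilliard system with unmatched viscosities. They compare two solutions in norms weaker than those of the energy, recover coercivity by inverting elliptic operators, and absorb a logarithmic loss by an Osgood argument. Here we measure functions of the density in a dual Sobolev norm, and we invert the viscous operator \emph{with the rough coefficient} $\lambda(\rho_1)$. Namely, we compare $\uu_1$ with the velocity field which, in a gas of density $\rho_1$, produces the same internal force as $\uu_2$ does in a gas of density $\rho_2$. This field is explicit because the shear viscosity is constant, and its use removes \eqref{mismatch} exactly. In exchange we must control its material derivative, which is why we need the second result above.

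Several tools come from the constant viscosity theory. The comparison of fluid particles and the dual norm of the density difference appear in \cite{Hoff06}, and were combined with time weights and a logarithmic estimate in \cite{DM}. Our way of bounding dual norms by trajectories follows \cite{Loe,CDL}, and the relative energy computation follows \cite{FJN}. For constant $\lambda$, our comparison amounts to subtracting the effective velocities of \cite{Has,DFP}, and we claim no novelty in that case. Estimates of the second material derivative of the velocity were used in \cite{Z,LZ} for densities with additional structure. We do not treat boundaries or a density dependent shear viscosity.
\smallskip

\textbf{Plan of the paper.} Section \ref{2} contains the notation, the notions of solution and the known global bound. In Section \ref{3} we compare a weak solution with a regular one. In Section \ref{4} we construct global regular solutions and deduce the main results. Appendices \ref{A} and \ref{B} deal with particle trajectories and with product and commutator estimates.

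\section{Preliminaries}
\label{2}

\subsection{Notation and Function Spaces}
We use the same symbols for spaces of scalar and vector valued functions on $\Omega$. The norm of $L^2$ is $\|\cdot\|$. For $1<r<\infty$, we write $r'=\frac r{r-1}$, and $W^{-1,r}$ is the dual of $W^{1,r'}$. Thus $L^2\hookrightarrow W^{-1,r}$, and $\nabla\Delta^{-1}$ maps the elements of $W^{-1,r}$ with zero mean boundedly into $L^r$. We set $(\nabla\ww)_{ij}=\partial_jw_i$, $\curl\ww=\partial_1w_2-\partial_2w_1$ and $\nabla^\perp=(-\partial_2,\partial_1)$. Then $\|\nabla\ww\|^2=\|\dv\ww\|^2+\|\curl\ww\|^2$. The Gagliardo-Nirenberg and Calder\'on-Zygmund inequalities read
\begin{align}
\label{GN}
&\|f\|_{L^r}\leq C\|f\|^{\frac2r}\|f\|_{H^1}^{1-\frac2r},&&2\leq r<\infty,\\
\label{CZ1}
&\|\nabla\ww\|_{L^r}\leq C\big(\|\dv\ww\|_{L^r}+\|\curl\ww\|_{L^r}\big),&&1<r<\infty,\\
\label{CZ2}
&\|\nabla f\|_{L^r}+\|\nabla g\|_{L^r}\leq C\|\nabla f+\nabla^\perp g\|_{L^r},&&1<r<\infty.
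\end{align}
Let $s=\dist(x,x')$ be the distance on $\Omega$, which is less than $1$, and let $M$ be the Hardy-Littlewood maximal operator. We shall use the classical pointwise bounds
\begin{align}
\label{LL}
|\ww(x)-\ww(x')|&\leq C\big(\|\dv\ww\|_{L^\infty}+\|\curl\ww\|_{L^\infty}\big)\,s\log(\e/s),\\
\label{max}
|f(x)-f(x')|&\leq Cs\big(M|\nabla f|(x)+M|\nabla f|(x')\big).
\end{align}
The second one holds for $f\in W^{1,1}$ and $x,x'$ outside a null set (see, e.g., \cite{CDL}).

For two nonnegative densities of unit mass we define
\begin{equation}
\label{dist}
\mathsf{d}(\rho_1,\rho_2)=\inf_\pi\int_{\Omega\times\Omega}
\min\big\{1,\ \dist(x_1,x_2)+|\log\rho_1(x_1)-\log\rho_2(x_2)|\big\}\,\d\pi,
\end{equation}
where $\pi$ ranges over the plans with marginals $\rho_1\,\d x$ and $\rho_2\,\d x$. Leaving the common mass in place shows that $\mathsf{d}(\rho_1,\rho_2)\leq\frac32\|\rho_1-\rho_2\|_{L^1}$.

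\subsection{Main Assumptions}
We assume \eqref{laws} with $\gamma>1$ and $\beta\geq1$. The condition $\beta>\frac43$ will be stated where it is needed. We set
$$
\nu(r)=2\mu+r^\beta,\qquad m=\max\Big\{3,\frac{2\gamma}{\gamma-1}\Big\},\qquad p=2m,\qquad \|\cdot\|_\ast=\|\cdot\|_{W^{-1,p}}.
$$
The initial data satisfy
\begin{equation}
\label{data}
0\leq\rho_0\in L^\infty,\qquad \int_\Omega\rho_0\,\d x=1,\qquad \uu_0\in H^1,
\end{equation}
where the value of the mass is fixed only for convenience. If $\rho\geq0$ has unit mass, then
\begin{equation}
\label{weight}
\|\sqrt\rho\,\ww\|\leq C\|\ww\|_{L^m},\qquad
\|\ww\|_{H^1}\leq C\big(\|\sqrt\rho\,\ww\|+\|\nabla\ww\|\big),
\end{equation}
with $C$ depending on a bound for $\|\rho\|_{L^\gamma}$. The first inequality is H\"older's. The second follows by writing the mean of $\ww$ as $\overline\ww=\int_\Omega\rho\ww\,\d x-\int_\Omega\rho(\ww-\overline\ww)\,\d x$.
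\smallskip

\noindent
\textbf{Convention on constants.} The letter $C$ stands for a constant depending only on $\mu,\beta,\gamma,T$, on the Lebesgue exponents involved, and on the bound $L$ or $L_0$ specified in each proof.

\subsection{Weak and Regular Solutions}
The effective viscous flux and the vorticity of a pair $(\rho,\uu)$ are
$$
G=\nu(\rho)\dv\uu-P(\rho),\qquad \omega=\curl\uu.
$$
For $h\in C^1([0,\infty))$ we write $\hat h(r)=h(r)-rh'(r)$.

\begin{definition}
\label{defweak}
Let \eqref{data} hold. A pair $(\rho,\uu)$ with $\rho\geq0$ is a weak solution to \eqref{system}-\eqref{ic} on $[0,T]$ if
\begin{align*}
&\rho\in L^\infty(0,T;L^\gamma),\quad \sqrt\rho\,\uu\in L^\infty(0,T;L^2),\\
&\uu\in L^2(0,T;H^1),\quad \lambda(\rho)\dv\uu\in L^1(0,T;L^1),
\end{align*}
and the following conditions hold.
\begin{itemize}
\item[(i)] For $h(r)=r$, and for each $h\in C^1([0,\infty))$ such that $h$ and $\hat h$ are bounded,
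\begin{equation}
\label{ren}
\partial_th(\rho)+\dv(h(\rho)\uu)=\hat h(\rho)\dv\uu
\end{equation}
in the sense of distributions, with initial value $h(\rho_0)$.
\item[(ii)] For all $\ww\in C_c^\infty(\Omega\times[0,T))$,
\begin{equation}
\label{mom}
\int_0^T\!\!\int_\Omega\Big(\rho\uu\cdot(\partial_t\ww+\uu\cdot\nabla\ww)-G\dv\ww-\mu\,\omega\curl\ww\Big)\d x\,\d t
=-\int_\Omega\rho_0\uu_0\cdot\ww(0)\,\d x.
\end{equation}
\item[(iii)] For almost every $t\in(0,T)$,
\begin{equation}
\label{EI}
\int_\Omega\Big(\frac{\rho|\uu|^2}2+\frac{\rho^\gamma}{\gamma-1}\Big)(t)\,\d x
+\int_0^t\!\!\int_\Omega\big(\nu(\rho)(\dv\uu)^2+\mu\omega^2\big)\d x\,\d s
\leq\int_\Omega\Big(\frac{\rho_0|\uu_0|^2}2+\frac{\rho_0^\gamma}{\gamma-1}\Big)\d x.
\end{equation}
\end{itemize}
\end{definition}

This is the usual notion of renormalized finite energy solution. Indeed, by truncation, (i) follows from the cases where $h(r)=r$ or $h'$ has compact support. We denote by $\dot f=\partial_tf+\uu\cdot\nabla f$ the material derivative, taken in the sense of distributions in $\Omega\times(0,T)$.

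\begin{definition}
\label{defreg}
A weak solution is regular, with bound $L$, if $G,\omega\in L^2(0,T;H^1)$,
\begin{equation}
\label{momreg}
\rho\dot\uu=\nabla G+\mu\nabla^\perp\omega\quad\text{a.e. in }\Omega\times(0,T),
\end{equation}
and
\begin{equation}
\label{reg}
\begin{split}
&\esssup_{0<t<T}\Big(\|\rho\|_{L^\infty}+\|\uu\|_{H^1}+\sqrt t\,\|\sqrt\rho\,\dot\uu\|+t\|\dot\uu\|_{H^1}\Big)\\
&\qquad+\int_0^T\Big(\|\sqrt\rho\,\dot\uu\|^2+t\|\dot\uu\|_{H^1}^2+t^2\|\dot G\|_{H^1}^2\Big)\,\d t\leq L.
\end{split}
\end{equation}
\end{definition}

No derivative of $\rho$ and no Lipschitz bound on $\uu$ is required. For a regular solution we have $\|G\|+\|\omega\|\leq C$, and \eqref{CZ2} gives
\begin{align}
\label{GH1}
\|G\|_{H^1}+\|\omega\|_{H^1}&\leq C\big(1+\|\sqrt\rho\,\dot\uu\|\big)\leq Ct^{-\frac12},\\
\label{GW3}
\|G\|_{W^{1,3}}+\|\omega\|_{W^{1,3}}&\leq C\big(1+\|\sqrt\rho\,\dot\uu\|^{\frac12}\|\dot\uu\|_{L^6}^{\frac12}\big)\leq Ct^{-\frac34}.
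\end{align}
In particular, $G$, $\omega$ and $\dv\uu$ are bounded by $Ct^{-\frac34}$.

The only result on the VK system that we use is the following global estimate of Huang and Li \cite{HL}, on which their construction of weak solutions rests.

\begin{theorem}
\label{HuangLi}
Let $\beta>\frac43$ and $\gamma>1$. Let $(\rho_0,\uu_0)$ be smooth data satisfying \eqref{data}, $\inf\rho_0>0$ and $\|\rho_0\|_{L^\infty}+\|\uu_0\|_{H^1}\leq L_0$. Then \eqref{system}-\eqref{ic} has a global strong solution and, for every $T>0$,
\begin{equation}
\label{HLbound}
\sup_{0\leq t\leq T}\big(\|\rho\|_{L^\infty}+\|\uu\|_{H^1}\big)+\int_0^T\|\sqrt\rho\,\dot\uu\|^2\,\d t\leq C(\mu,\beta,\gamma,T,L_0).
\end{equation}
\end{theorem}

\begin{remark}
\label{smooth}
These strong solutions satisfy $\rho\in L^\infty(0,T;W^{1,q})$ with $q>2$ and $\nabla\uu\in L^1(0,T;L^\infty)$. Hence the density stays positive, and the standard bootstrap shows that they are smooth. This is used only to justify computations.
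\end{remark}

\section{Uniqueness of Weak Solutions}
\label{3}

\noindent
We show here that a regular solution is the only weak solution with its initial datum. Its existence will be proved in Section \ref{4}.

\begin{theorem}
\label{uniq}
Let $\beta\geq1$, $\gamma>1$ and let \eqref{data} hold. If $(\rho_1,\uu_1)$ is a weak solution and $(\rho_2,\uu_2)$ is a regular solution on $[0,T]$, both with initial datum $(\rho_0,\uu_0)$, then they coincide almost everywhere in $\Omega\times(0,T)$.
\end{theorem}

\begin{proof}
Until the last lines of the proof we allow different data $(\rho_{0i},\uu_{0i})$, $i=1,2$, satisfying \eqref{data}. Let $L$ be a bound for the regular solution and for $\|\rho_{0i}\|_{L^\infty}+\|\uu_{0i}\|_{H^1}$, and put $R=\e L$. By \eqref{EI} and conservation of mass, \eqref{weight} holds uniformly in time for both densities. The symbols $G$, $\omega$, $\dot G$ and $\dot\uu_2$ refer to the second solution. We set
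$$
\uu=\uu_1-\uu_2,\qquad [h]=h(\rho_1)-h(\rho_2),
$$
and
$$
k(t)=1+\|G\|_{H^1}+\|\omega\|_{H^1}+\sqrt t\,\|\dot\uu_2\|_{H^1}+t\|\dot G\|_{H^1}.
$$
By \eqref{reg} and \eqref{GH1}, $\|k\|_{L^2(0,T)}\leq C$. Pointwise statements in time hold for almost every $t$.

We split the pressure as $P=P_\flat+P_\sharp$. Here $P_\flat$ is smooth on $(0,\infty)$, equals $P$ on $[0,R]$, is constant on $[2R,\infty)$, and satisfies $0\leq P_\flat\leq P$. We put
$$
a=\frac1\nu,\qquad b=\frac{P_\flat}\nu,\qquad\text{so that}\qquad \dv\uu_2=a(\rho_2)G+b(\rho_2).
$$
Since $\beta,\gamma\geq1$, the functions $a,b,\hat a,\hat b$ are bounded and Lipschitz on $[0,\infty)$.
\smallskip

\noindent
\textbf{1. Dual norms of the density difference.}
Fix a plan $\pi$ with marginals $\rho_{01}\d x$ and $\rho_{02}\d x$. Lemma \ref{lagr} provides a random curve $(X_i,Y_i)$ for each solution. We disintegrate their laws with respect to $X_i(0)$ and glue them along $\pi$. Both curves are then defined on one probability space, and $(X_1(0),X_2(0))$ has law $\pi$. We denote the probability by $\mathbb{P}$, the expectation by $\mathbb{E}$, and the norm of $L^r(\mathbb P)$ by $|\cdot|_r$.

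Let $t_\ast\in[0,T]\cup\{\infty\}$ be the first time at which $|Y_1-Y_2|\geq1$, and let $A_t=\{t<t_\ast\}$. We define
\begin{gather*}
\xi(t)=\dist(X_1,X_2)(t\wedge t_\ast),\qquad y(t)=\min\{1,|Y_1-Y_2|(t\wedge t_\ast)\},\\
\N(t)=|\xi(t)|_p+|y(t)|_2.
\end{gather*}
Since $Y_2\leq\log L$, we have $Y_1<\log R$ on $A_t$. Therefore
\begin{equation}
\label{good}
\rho_i(X_i,t)=\e^{Y_i}\leq R,\qquad Y_i'=-\dv\uu_i(X_i,t)\qquad\text{on }A_t.
\end{equation}
As $X_i(t)$ has law $\rho_i(t)\d x$ and $y=1$ outside $A_t$, it follows that
\begin{equation}
\label{push}
|\mathbf 1_{A_t}f(X_i)|_r\leq C\|f\|_{L^r},\qquad
\int_{\{\rho_1>R\}}\rho_1\,\d x\leq\mathbb P(A_t^c)\leq\N^2.
\end{equation}

We claim that, for every bounded Lipschitz function $h$ on $[0,\infty)$,
\begin{equation}
\label{dual}
\|[h]\|_\ast\leq C_h\,\N.
\end{equation}
We may assume $h(0)=0$. Then $g(r)=h(r)/r$ and $rg(r)^2$ are bounded, and $s\mapsto g(\e^s)$ is Lipschitz. For smooth $\zeta$, with $r_i=\rho_i(X_i,t)$, we have
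$$
\int_\Omega[h]\zeta\,\d x=\mathbb E\big(g(r_1)\zeta(X_1)-g(r_2)\zeta(X_2)\big).
$$
The contribution of $A_t^c$ is at most
$$
\mathbb P(A_t^c)^{\frac12}\sum_{i=1}^2\Big(\int_\Omega\rho_i\,g(\rho_i)^2\zeta^2\,\d x\Big)^{\frac12}\leq C_h\N\|\zeta\|.
$$
On $A_t$, by \eqref{max} and \eqref{good}, the integrand is bounded by
$$
C_h\,y\,|\zeta(X_2)|+C_h\,\xi\big(M|\nabla\zeta|(X_1)+M|\nabla\zeta|(X_2)\big).
$$
By \eqref{push} and the maximal theorem, this contributes at most $C_h\N(\|\zeta\|+\|\nabla\zeta\|_{L^{p'}})$. Since $W^{1,p'}\hookrightarrow L^2$, \eqref{dual} follows.

Next we write $\rho_1-\rho_2=[h]+(\rho_1-R)_+$ with $h(r)=\min\{r,R\}$. By \eqref{push} and interpolation between $L^1$ and $L^\gamma$, the norm of $(\rho_1-R)_+$ in $L^{2\gamma/(\gamma+1)}$ is at most $C\N$. A product of two $H^1$ functions lies in $W^{1,p'}$ and in every $L^r$ with $r<\infty$. Hence
\begin{equation}
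\label{dual2}
\Big|\int_\Omega(\rho_1-\rho_2)\,\ww\cdot\widetilde\ww\,\d x\Big|\leq C\N\|\ww\|_{H^1}\|\widetilde\ww\|_{H^1},\qquad\forall\,\ww,\widetilde\ww\in H^1.
\end{equation}

\noindent
\textbf{2. The comparison field.}
The set $\{\rho_1\leq2\}$ has measure at least $\frac12$, so $\int_\Omega a(\rho_1)\,\d x\geq\frac12a(2)$. We can thus choose $c=c(t)$ such that
$$
f=G[a]+[b]+c\,a(\rho_1)
$$
has zero mean. We define
$$
\ps=\nabla\Delta^{-1}f,\qquad \vv=\uu_2+\ps,\qquad \zz=\uu_1-\vv,\qquad Z=\|\zz\|_{H^1}.
$$
By construction,
\begin{equation}
\label{divv}
\dv\vv=a(\rho_1)(G+c)+b(\rho_1),\qquad \curl\vv=\omega.
\end{equation}
This gives the identities on which the proof is based:
\begin{equation}
\label{key}
\nu(\rho_1)\dv\uu_1-P_\flat(\rho_1)=\nu(\rho_1)\dv\zz+G+c,\qquad \curl\uu_1=\curl\zz+\omega.
\end{equation}
Clearly $|c|\leq C(1+\|G\|)\leq C$. Then \eqref{divv}, \eqref{CZ1} and \eqref{GW3} yield
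\begin{equation}
\label{vbounds}
\|\vv\|_{H^1}\leq C,\qquad \|\nabla\vv\|_{L^p}+\|\nabla\uu_2\|_{L^p}\leq Ck,\qquad \|\dv\vv\|_{L^\infty}\leq Ct^{-\frac34}.
\end{equation}
In particular, $Z\in L^2(0,T)$. Moreover, $|c|$ is controlled by the norm of $G[a]+[b]$ in any space $W^{-1,r}$. Combining \eqref{dual}, Lemma \ref{prod}, \eqref{GH1} and \eqref{GW3}, we obtain
\begin{equation}
\label{psib}
|c|+\|\ps\|_{L^p}\leq Ct^{-\frac34}\N,\qquad \|\ps\|_{L^m}\leq Ct^{-\frac12}\N,\qquad
\|\uu\|_{L^p}\leq C\big(Z+t^{-\frac34}\N\big),
\end{equation}
where the last bound uses $\uu=\zz+\ps$.
\smallskip

\noindent
\textbf{3. The material derivative of the comparison field.}
We have
$$
\partial_t\vv+\uu_1\cdot\nabla\vv=\dot\uu_2+\FF,\qquad
\FF=\partial_t\ps+\uu_2\cdot\nabla\ps+\uu\cdot\nabla\vv,
$$
and we claim that
\begin{equation}
\label{Fest}
\|\FF\|_{L^m}\leq Ck\Big(Z+\frac\N t\Big).
\end{equation}
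Let $\TT g=\partial_tg+\dv(g\uu_2)$. For $h\in\{a,b\}$, equation \eqref{ren} gives
$$
\TT h(\rho_1)=\hat h(\rho_1)\dv\uu_1-\dv(h(\rho_1)\uu),\qquad
\TT h(\rho_2)=\hat h(\rho_2)\dv\uu_2.
$$
Subtracting, and using \eqref{divv} to express $\dv\uu_1$, we find
$$
\TT[h]=\hat h(\rho_1)\big(\dv\zz+c\,a(\rho_1)\big)+G[\hat ha]+[\hat hb]-\dv(h(\rho_1)\uu).
$$
Here density differences are multiplied only by the regular function $G$. We may therefore apply \eqref{dual}, \eqref{prod2} and \eqref{psib}. Since also $\|\TT a(\rho_1)\|_\ast\leq C(1+Z)$ and $|c|\leq C\min\{1,t^{-\frac34}\N\}$, we get
\begin{equation}
\label{Test}
\|\TT[a]\|_\ast+\|\TT[b]\|_\ast+|c|\,\|\TT a(\rho_1)\|_\ast\leq C\big(Z+t^{-\frac34}\N\big).
\end{equation}
For each $\tau>0$ we have $G\in H^1(\Omega\times(\tau,T))$, because $\partial_tG=\dot G-\uu_2\cdot\nabla G$. So the product of $G$ with a test function is admissible in \eqref{ren} for $h=a$. It follows that $c$ is locally absolutely continuous on $(0,T]$, and that
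$$
\TT f=\mathcal R+c'a(\rho_1),\qquad
\mathcal R=\dot G[a]+G\,\TT[a]+\TT[b]+c\,\TT a(\rho_1).
$$
As $\TT f$ has zero mean, $|c'|\leq C|\langle\mathcal R,1\rangle|$. Hence, by \eqref{prod1}, \eqref{dual} and \eqref{Test},
\begin{align*}
\|\TT f\|_{W^{-1,m}}\leq C\|\mathcal R\|_{W^{-1,m}}
&\leq C\|\dot G\|_{H^1}\N+C(1+\|G\|_{H^1})\big(Z+t^{-\frac34}\N\big)\\
&\leq Ck\Big(Z+\frac\N t\Big).
\end{align*}
Finally,
$$
\FF=\nabla\Delta^{-1}\TT f+\Big(\uu_2\cdot\nabla\ps-\nabla\Delta^{-1}\dv(\uu_2\dv\ps)\Big)+\uu\cdot\nabla\vv.
$$
By Lemma \ref{comm}, the $L^m$ norm of the last two terms is at most $C\|\nabla\uu_2\|_{L^p}\|\ps\|_{L^p}+\|\uu\|_{L^p}\|\nabla\vv\|_{L^p}$. Thus \eqref{Fest} follows from \eqref{vbounds} and \eqref{psib}.
\smallskip

\noindent
\textbf{4. The relative energy.}
Let
$$
\Pi_\flat(r)=r\int_0^r\frac{P_\flat(s)}{s^2}\,\d s,\qquad \Pi_\sharp(r)=r\int_0^r\frac{P_\sharp(s)}{s^2}\,\d s,\qquad K_i=\frac12\int_\Omega\rho_i|\uu_i|^2\,\d x,
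$$
where $K_i(0)$ is computed from the data. Then $\Pi_\flat+\Pi_\sharp=\frac{r^\gamma}{\gamma-1}$, the function $\Pi_\flat$ is affine for large $r$, and $\hat\Pi_\flat=-P_\flat$. In particular,
\begin{equation}
\label{Psharp}
0\leq P_\sharp(r)\leq C\big(\Pi_\sharp(r)+r\mathbf 1_{\{r>R\}}\big).
\end{equation}
By linearity, \eqref{ren} holds for $h=\Pi_\flat$. We integrate it and subtract the result from \eqref{EI}. Since $\Pi_\sharp(\rho_{0i})=0$, we obtain
\begin{equation}
\label{KI}
\begin{split}
&K_i(t)+\int_\Omega\Pi_\sharp(\rho_i(t))\,\d x\\
&\quad+\int_0^t\!\!\int_\Omega\Big(\big(\nu(\rho_i)\dv\uu_i-P_\flat(\rho_i)\big)\dv\uu_i+\mu(\curl\uu_i)^2\Big)\d x\,\d s\leq K_i(0).
\end{split}
\end{equation}
The last integrand is bounded below by $-C$.

Let $\tau>0$. By \eqref{divv}, \eqref{GW3} and \eqref{Fest}, the field $\vv$ belongs to $W^{1,1}(\tau,T;L^m)$ and to $L^\infty(\tau,T;W^{1,r})$ for all $r<\infty$, and $\dv\vv$ is bounded on $\Omega\times(\tau,T)$. On the other hand, $\rho_1\uu_1\in L^\infty(0,T;L^{m'})$ and $\rho_1\uu_1\otimes\uu_1\in L^1(0,T;L^r)$ for some $r>1$. The only terms in \eqref{mom} which are merely integrable multiply the divergence of the test function. By mollification we may therefore test the momentum equation of the first solution with $\vv$, and its continuity equation with $\frac12|\vv|^2$, between almost any two times $0<\tau<t$. We subtract the first identity from \eqref{KI} and add the second. With
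$$
E=\int_\Omega\Big(\frac12\rho_1|\zz|^2+\Pi_\sharp(\rho_1)\Big)\d x,\qquad
E_\tau=K_1(0)-K_1(\tau)+\frac12\|\sqrt{\rho_1}\zz(\tau)\|^2+C\tau,
$$
the outcome is
\begin{align*}
E(t)&+\int_\tau^t\!\!\int_\Omega\Big(\big(\nu(\rho_1)\dv\uu_1-P_\flat(\rho_1)\big)\dv\zz+\mu\curl\uu_1\curl\zz\Big)\d x\,\d s\\
&\leq E_\tau-\int_\tau^t\!\!\int_\Omega\Big(\rho_1(\dot\uu_2+\FF)\cdot\zz+P_\sharp(\rho_1)\dv\vv\Big)\d x\,\d s.
\end{align*}
By \eqref{key} and \eqref{momreg}, the space integral on the left equals
$$
\int_\Omega\Big(\nu(\rho_1)(\dv\zz)^2+\mu(\curl\zz)^2-\rho_2\dot\uu_2\cdot\zz\Big)\d x.
$$
No term of the form \eqref{mismatch} remains, and we arrive at
\begin{equation}
\label{RE}
E(t)+\mu\int_\tau^t\|\nabla\zz\|^2\,\d s\leq E_\tau+\int_\tau^t(\mathcal I_1+\mathcal I_2+\mathcal I_3)\,\d s.
\end{equation}
The three terms are defined and estimated as follows. By \eqref{dual2},
$$
\mathcal I_1=-\int_\Omega(\rho_1-\rho_2)\dot\uu_2\cdot\zz\,\d x\leq Ck\,\frac{\N}{\sqrt t}\,Z.
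$$
By \eqref{weight} and \eqref{Fest},
$$
\mathcal I_2=-\int_\Omega\rho_1\FF\cdot\zz\,\d x\leq Ck\sqrt E\,\Big(Z+\frac\N t\Big).
$$
By \eqref{Psharp}, \eqref{push} and \eqref{vbounds},
$$
\mathcal I_3=-\int_\Omega P_\sharp(\rho_1)\dv\vv\,\d x\leq Ct^{-\frac34}(E+\N^2).
$$
Since $Z^2\leq C(E+\|\nabla\zz\|^2)$, Young's inequality provides $c_0>0$ such that, for all $\varepsilon>0$,
\begin{equation}
\label{Eineq}
E(t)+2c_0\int_\tau^tZ^2\,\d s\leq E_\tau+\varepsilon\int_\tau^t\frac{\N^2}{s^2}\,\d s
+C_\varepsilon\int_\tau^t\big(k^2+s^{-\frac34}\big)\Big(E+\frac{\N^2}s\Big)\d s.
\end{equation}

\noindent
\textbf{5. The Osgood inequality.}
The functions $\xi$ and $y$ are constant after $t_\ast$. On $A_t$ we have
$$
|\xi'|\leq|\uu_1(X_1)-\uu_2(X_2)|,\qquad |y'|\leq|\dv\uu_1(X_1)-\dv\uu_2(X_2)|.
$$
By \eqref{push} and Minkowski's inequality, $\N$ is absolutely continuous and
\begin{equation}
\label{crude}
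|\N'|\leq|\xi'|_p+|y'|_2\leq C\big(1+\|\uu_1\|_{H^1}\big).
\end{equation}
We now refine this bound. Let $\ell(s)=s\log(\e+1/s)$, which is increasing. For $0<n\leq1$ we have $\xi\log(\e/\xi)\leq(\xi+n)\log(\e/n)$. Taking $n=|\xi|_p$, and using \eqref{LL} for $\uu_2$ together with \eqref{psib}, we obtain
$$
|\xi'|_p\leq C\|\uu\|_{L^p}+Ct^{-\frac34}|\xi\log(\e/\xi)|_p\leq CZ+Ct^{-\frac34}\ell(\N).
$$
On $A_t$, \eqref{divv} and \eqref{good} give
\begin{align*}
\dv\uu_1(X_1)-\dv\uu_2(X_2)
&=\dv\zz(X_1)+a(\e^{Y_1})\big(c+G(X_1)-G(X_2)\big)\\
&\quad+\big(a(\e^{Y_1})-a(\e^{Y_2})\big)G(X_2)+b(\e^{Y_1})-b(\e^{Y_2}).
\end{align*}
We apply \eqref{max} to $G$. Since $p\geq6$, we find
$$
|y'|_2\leq C\big(Z+|c|+|\xi|_6\|\nabla G\|_{L^3}+(1+\|G\|_{L^\infty})|y|_2\big)\leq CZ+Ct^{-\frac34}\N.
$$
Thus $\N'\leq CZ+Ct^{-\frac34}\ell(\N)$. We multiply by $2\N/t$ and use
$$
\log(\e+1/\N)\leq C\log(\e+1/t)\log(\e+t/\N^2).
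$$
This leads to
\begin{equation}
\label{Nineq}
\ddt\frac{\N^2}t+\frac{\N^2}{2t^2}\leq C_1Z^2+Ct^{-\frac34}\log(\e+1/t)\,\ell\Big(\frac{\N^2}t\Big).
\end{equation}
Let $\kappa=\min\{1,c_0/C_1\}$, and set
$$
\HH=E+\kappa\frac{\N^2}t,\qquad \HH_\tau=E_\tau+\kappa\frac{\N(\tau)^2}\tau.
$$
We add $\kappa$ times the integral of \eqref{Nineq} to \eqref{Eineq} with $\varepsilon=\kappa/2$. The result is
\begin{equation}
\label{Osg}
\HH(t)+c_0\int_\tau^tZ^2\,\d s\leq\HH_\tau+\int_\tau^t\mathcal Y\,\ell(\HH)\,\d s,
\end{equation}
where $\mathcal Y=C\big(k^2+t^{-\frac34}\log(\e+1/t)\big)$ satisfies $\|\mathcal Y\|_{L^1(0,T)}\leq C$.

Suppose that $\HH_\tau\leq\sigma$ for some $\sigma\in(0,1]$. Let $W$ be the right-hand side of \eqref{Osg} with $\sigma$ in place of $\HH_\tau$. Then $W'\leq\mathcal Y\ell(W)$, and in particular $W\leq C$. Hence $W'\leq\mathcal YW\log(C_2/W)$ for a large $C_2$. As in \cite{GMT}, an integration gives
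\begin{equation}
\label{Holder}
\HH(t)+c_0\int_\tau^tZ^2\,\d s\leq C_2\Big(\frac\sigma{C_2}\Big)^{\exp(-\int_0^T\mathcal Y\,\d s)},\qquad\text{for a.e. }t\in(\tau,T).
\end{equation}
None of these constants depends on $\tau$.
\smallskip

\noindent
\textbf{6. The initial layer.}
It remains to bound $\HH_\tau$. Some care is needed, since $\uu_i(\tau)$ need not converge to $\uu_{0i}$ in the vacuum. Let
$$
\varpi(\tau)=\sqrt\tau+\|\uu_1\|_{L^2(0,\tau;H^1)}+\|\lambda(\rho_1)\dv\uu_1\|_{L^1(0,\tau;L^1)}.
$$
This quantity tends to zero with $\tau$, and we assume $\varpi=\varpi(\tau)\leq1$. By \eqref{crude},
\begin{equation}
\label{Ntau}
\N(\tau)\leq\N(0)+C\sqrt\tau\,\varpi.
\end{equation}
Let $\ww_i$ be the mollification of $\uu_{0i}$ at scale $\sqrt\varpi$. Then $\|\nabla\ww_i\|_{L^\infty}\leq C\varpi^{-\frac12}$ and, by \eqref{GN}, $\|\ww_i-\uu_{0i}\|_{L^m}\leq C\varpi^{\frac1m}$. Testing the momentum equation with $\ww_i$ and the continuity equation with $|\ww_i|^2$, we get
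$$
\Big|\int_\Omega\big(\rho_i\uu_i(\tau)-\rho_{0i}\uu_{0i}\big)\cdot\ww_i\,\d x\Big|
+\Big|\int_\Omega\big(\rho_i(\tau)-\rho_{0i}\big)|\ww_i|^2\,\d x\Big|\leq C\varpi\|\nabla\ww_i\|_{L^\infty}\leq C\sqrt\varpi.
$$
By \eqref{weight}, replacing $\ww_i$ with $\uu_{0i}$ costs at most $C\varpi^{\frac1m}$. Expanding the square, we deduce
$$
\frac12\|\sqrt{\rho_i(\tau)}(\uu_i(\tau)-\uu_{0i})\|^2+K_i(0)-K_i(\tau)\leq C\varpi^{\frac1m}.
$$
Since $K_i(0)-K_i(\tau)\geq-C\tau$ by \eqref{KI}, both the first term and $K_i(0)-K_i(\tau)$ are at most $C\varpi^{\frac1m}$. Furthermore, \eqref{dual2} shows that, at time $\tau$,
$$
\|\sqrt{\rho_1}(\uu_2-\uu_{02})\|^2\leq\|\sqrt{\rho_2}(\uu_2-\uu_{02})\|^2+C\N(\tau).
$$
Applying \eqref{weight} and \eqref{GN} to $\uu_{01}-\uu_{02}$, we conclude that
\begin{equation}
\label{utau}
\|\sqrt{\rho_1}\uu(\tau)\|^2\leq C\Big(\varpi(\tau)^{\frac1m}+\N(0)+\|\uu_{01}-\uu_{02}\|^{\frac4m}\Big).
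\end{equation}
Finally, $\|\sqrt{\rho_1}\ps(\tau)\|^2\leq C\N(\tau)^2/\tau$ by \eqref{psib}, and $\N(0)\leq\tau+\N(0)^2/\tau$. Therefore
\begin{equation}
\label{Htau}
\HH_\tau\leq C\Big(\varpi(\tau)^{\frac1m}+\frac{\N(0)^2}\tau+\|\uu_{01}-\uu_{02}\|^{\frac4m}\Big).
\end{equation}

Assume now that the data coincide, and let $\pi$ be the diagonal plan. Then $\N(0)=0$, and the right-hand side of \eqref{Htau} vanishes as $\tau\to0$. By \eqref{Holder}, $\N=0$ and $\zz=\bm0$. Thus $\rho_1=\rho_2$ by \eqref{dual2}, and $\uu_1=\uu_2$ by \eqref{psib}.
\end{proof}

The same estimates give continuous dependence on the data.

\begin{proposition}
\label{stab}
Let $\beta\geq1$ and $\gamma>1$. Let $(\rho_i,\uu_i)$, $i=1,2$, be regular solutions on $[0,T]$ with bound $L$, whose data satisfy \eqref{data} and $\|\rho_{0i}\|_{L^\infty}+\|\uu_{0i}\|_{H^1}\leq L$. There exist $C>0$ and $\vartheta\in(0,1)$, depending only on $\mu,\beta,\gamma,T,L$, such that, whenever $\mathsf d(\rho_{01},\rho_{02})+\|\uu_{01}-\uu_{02}\|\leq\delta$,
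\begin{equation}
\label{stab1}
\esssup_{0<t<T}\Big(\mathsf d(\rho_1,\rho_2)+\|\sqrt{\rho_1}(\uu_1-\uu_2)\|\Big)+\|\uu_1-\uu_2\|_{L^2(0,T;L^2)}\leq C\delta^\vartheta.
\end{equation}
In addition, for every Lipschitz function $h$ on $[0,L]$,
\begin{equation}
\label{stab2}
\|h(\rho_1)-h(\rho_2)\|_{L^\infty(0,T;H^{-1})}\leq C_h\delta^\vartheta.
\end{equation}
\end{proposition}

\begin{proof}
The left-hand sides are bounded, so we may assume that $\delta$ is positive and small. We keep the notation of the previous proof and choose a plan $\pi$ of cost at most $2\delta$ in \eqref{dist}. Then $\N(0)\leq C\delta^{\frac1p}$. Using the law of $(X_1(t),X_2(t))$ as a plan, we see that $\mathsf d(\rho_1(t),\rho_2(t))\leq\N(t)$. Also, $\|[h]\|_{H^{-1}}\leq C_h\N$ by \eqref{dual}. Since the first solution is now regular, $\varpi(t)\leq C\sqrt t$.

We pick $\tau\in(\frac12\delta^{\frac1p},\delta^{\frac1p})$ outside the exceptional null set. By \eqref{Htau}, $\HH_\tau\leq C\delta^{\frac1{2mp}}$. On $(\tau,T)$ the desired bounds follow from \eqref{Holder}, because \eqref{psib} gives
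$$
\N^2+\|\sqrt{\rho_1}\uu\|^2\leq C\HH,\qquad \|\uu\|^2\leq C(Z^2+\HH).
$$
On $(0,\tau)$ they follow from \eqref{Ntau} and \eqref{utau}, applied at time $t$, and from $\|\uu\|\leq C$.
\end{proof}

\section{Global Regular Solutions and Well-Posedness}
\label{4}

\noindent
We now verify that a regular solution exists for all data in \eqref{data}. The point is to estimate $\nabla\dot G$ using neither derivatives of the density nor a lower bound for it.

\begin{theorem}
\label{exist}
Let $\beta>\frac43$, $\gamma>1$ and $T>0$. Assume \eqref{data} and $\|\rho_0\|_{L^\infty}+\|\uu_0\|_{H^1}\leq L_0$. Then \eqref{system}-\eqref{ic} has a regular solution on $[0,T]$, with a bound $L=L(\mu,\beta,\gamma,T,L_0)$.
\end{theorem}

\begin{proof}
We regularize the data by the heat kernel. This gives smooth data with positive density, unit mass and the same bound $L_0$, which converge in $L^1\times H^1$. In Steps 1 to 3, $(\rho,\uu)$ is one of the corresponding smooth solutions (see Theorem \ref{HuangLi} and Remark \ref{smooth}). All constants are independent of the regularization.
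\smallskip

\noindent
\textbf{1. The equation for the acceleration.}
We introduce
$$
\mathbb S(\ww)=\begin{pmatrix}\nu(\rho)\dv\ww&-\mu\curl\ww\\ \mu\curl\ww&\nu(\rho)\dv\ww\end{pmatrix},\qquad
\Sigma=\mathbb S(\uu)-P(\rho)I=\begin{pmatrix}G&-\mu\omega\\ \mu\omega&G\end{pmatrix},
$$
and $\Gamma=1+|\nabla\uu|$. The momentum equation is $\rho\dot\uu=\dv\Sigma$, the divergence being taken by rows. From \eqref{CZ1}, \eqref{CZ2} and \eqref{HLbound} we infer
\begin{equation}
\label{ell}
\|\Gamma\|+\|\Sigma\|\leq C,\qquad \|\Gamma\|_{L^r}\leq C(1+\|\Sigma\|_{L^r}),\qquad \|\nabla\Sigma\|_{L^r}\leq C\|\rho\dot\uu\|_{L^r}.
\end{equation}
Applying $\partial_t+\dv(\uu\,\cdot)$ to each component of the momentum equation, we obtain
\begin{equation}
\label{ddu}
\rho\ddot\uu=\dv(\dot\Sigma+B),\qquad B_{ij}=\Sigma_{ij}\dv\uu-\Sigma_{il}\partial_lu_j,
\end{equation}
with summation over repeated indices. The second derivatives of $\uu$ cancel in $\dv B$:
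\begin{equation}
\label{divB}
\partial_jB_{ij}=\partial_j\Sigma_{ij}\dv\uu-\partial_j\Sigma_{il}\,\partial_lu_j.
\end{equation}
Since $\dot\rho=-\rho\dv\uu$ and $(\nabla\ww)^{\textstyle\cdot}=\nabla\dot\ww-\nabla\ww\nabla\uu$, we have
\begin{equation}
\label{Sdot}
|\dot\Sigma-\mathbb S(\dot\uu)|\leq C\Gamma^2,\qquad \rho\ddot\uu=\dv\big(\mathbb S(\dot\uu)+Q\big).
\end{equation}
Here $Q$ is a polynomial of degree two in $\nabla\uu$, whose coefficients are linear combinations of $1$, $\rho^\beta$ and $\rho^\gamma$. Consequently,
\begin{equation}
\label{Q}
|Q|\leq C\Gamma^2,\qquad |\dot Q|\leq C\Gamma\big(|\nabla\dot\uu|+\Gamma^2\big).
\end{equation}

\noindent
\textbf{2. Hoff's estimate.}
This step is known (see \cite{Hoff95,HL}). We multiply the equation in \eqref{Sdot} by $\dot\uu$. Since $\int_\Omega\mathbb S(\ww):\nabla\ww\,\d x\geq\mu\|\nabla\ww\|^2$, the bounds \eqref{GN} and \eqref{ell} give
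$$
\ddt\|\sqrt\rho\,\dot\uu\|^2+\mu\|\nabla\dot\uu\|^2\leq C\|\Gamma\|_{L^4}^4\leq C\big(1+\|\sqrt\rho\,\dot\uu\|^2\big).
$$
We multiply by $t$ and use \eqref{HLbound} and \eqref{weight}. Then
\begin{equation}
\label{level2}
\sup_{0<t<T}t\|\sqrt\rho\,\dot\uu\|^2+\int_0^Tt\|\dot\uu\|_{H^1}^2\,\d t\leq C.
\end{equation}
By \eqref{GN} and \eqref{ell} again, $\|\Gamma\|_{L^4}\leq Ct^{-\frac14}$ and $\|\Gamma\|_{L^8}\leq Ct^{-\frac38}$.
\smallskip

\noindent
\textbf{3. The estimate of $\dot G$.}
Let
$$
\Lambda=\int_\Omega\Big(\frac12\mathbb S(\dot\uu)+Q\Big):\nabla\dot\uu\,\d x,\qquad\text{so that}\qquad
\frac\mu4\|\nabla\dot\uu\|^2-\frac Ct\leq\Lambda\leq C\|\nabla\dot\uu\|^2+\frac Ct.
$$
We multiply the equation in \eqref{Sdot} by $\ddot\uu$ and integrate by parts. We then use $\nabla\ddot\uu=(\nabla\dot\uu)^{\textstyle\cdot}+\nabla\dot\uu\nabla\uu$, the symmetry of $\mathbb S(\ww):\nabla\widetilde\ww$, and the rule $\ddt\int_\Omega g\,\d x=\int_\Omega(\dot g+g\dv\uu)\,\d x$. In view of \eqref{Q} and $\|\Gamma\|\leq C$, this gives
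\begin{equation}
\label{Lam}
\ddt\Lambda+\|\sqrt\rho\,\ddot\uu\|^2\leq C\int_\Omega\Gamma\big(|\nabla\dot\uu|^2+\Gamma^2|\nabla\dot\uu|\big)\,\d x
\leq C\big(\|\nabla\dot\uu\|_{L^4}^2+\|\Gamma\|_{L^8}^4\big).
\end{equation}
By \eqref{CZ1}, \eqref{Sdot} and \eqref{GN},
$$
\|\nabla\dot\uu\|_{L^4}^2\leq C\|\dot\Sigma\|\|\dot\Sigma\|_{H^1}+Ct^{-\frac32},\qquad
\|\dot\Sigma\|\leq C\big(\|\nabla\dot\uu\|+t^{-\frac12}\big).
$$
Moreover, $\dv\dot\Sigma=\nabla\dot G+\mu\nabla^\perp\dot\omega$. Hence \eqref{CZ2}, \eqref{ddu}, \eqref{divB} and \eqref{ell} imply
\begin{equation}
\label{gradS}
\|\nabla\dot\Sigma\|\leq C\big(\|\rho\ddot\uu\|+\|\Gamma\|_{L^4}\|\nabla\Sigma\|_{L^4}\big)
\leq C\big(\|\sqrt\rho\,\ddot\uu\|+t^{-\frac14}\|\dot\uu\|_{H^1}\big).
\end{equation}
We insert these bounds in \eqref{Lam}. By Young's inequality,
$$
\ddt\Lambda+\frac12\|\sqrt\rho\,\ddot\uu\|^2\leq C\big(t^{-\frac12}\|\dot\uu\|_{H^1}^2+t^{-\frac32}\big),
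$$
and therefore
$$
\ddt(t^2\Lambda)+\frac{t^2}2\|\sqrt\rho\,\ddot\uu\|^2\leq C\big(1+t\|\dot\uu\|_{H^1}^2\big).
$$
The right-hand side is integrable by \eqref{level2}. Recalling \eqref{weight} and \eqref{gradS}, we obtain
$$
\sup_{0<t<T}t^2\|\dot\uu\|_{H^1}^2+\int_0^Tt^2\|\dot G\|_{H^1}^2\,\d t\leq C.
$$
Thus \eqref{reg} holds uniformly for the approximate solutions.
\smallskip

\noindent
\textbf{4. Passage to the limit.}
Denote the approximate solutions by $(\rho_n,\uu_n)$. The sequences $\uu_n$ and $G_n$ are bounded in $L^\infty(0,T;L^2)$, and in $H^1(\Omega\times(\tau,T))$ for each $\tau>0$. Along a subsequence they converge strongly in $L^2(\Omega\times(0,T))$ to some $\uu$ and $G$, while $\rho_n\rightharpoonup\rho$ weakly-$\ast$ in $L^\infty$. The pair $(\rho,\uu)$ solves the continuity equation. It is renormalized by \cite{DL}, since $\rho$ is bounded and $\uu\in L^\infty(0,T;H^1)$.

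Strong convergence of the densities follows from the argument of Lions \cite{Lions}. Let a bar denote weak limits along a further subsequence, and set
$$
D(t)=\int_\Omega\big(\overline{\rho_n\log\rho_n}-\rho\log\rho\big)\,\d x.
$$
By uniform convexity on bounded sets, $\int_\Omega\overline{|\rho_n-\rho|^2}\,\d x\leq CD$. The renormalized equations give
\begin{align*}
D(t)&=-\lim_{n\to\infty}\int_0^t\!\!\int_\Omega(\rho_n-\rho)\dv\uu_n\,\d x\,\d s\\
&=-\lim_{n\to\infty}\int_0^t\!\!\int_\Omega(\rho_n-\rho)\Big(\frac{G+P(\rho_n)}{\nu(\rho_n)}-\frac{G+P(\rho)}{\nu(\rho)}\Big)\d x\,\d s
\leq C\int_0^ts^{-\frac34}D(s)\,\d s,
\end{align*}
where we used the strong convergence of $G_n$ and \eqref{GW3}. Gronwall's lemma yields $D=0$, so $\rho_n\to\rho$ in $L^r(\Omega\times(0,T))$ for all $r<\infty$. We can now pass to the limit in \eqref{ren} and \eqref{mom}, and $G$ is the effective flux of $(\rho,\uu)$. By the strong convergence of $\uu_n$, the material derivatives $\dot\uu_n$ and $\dot G_n$ converge to $\dot\uu$ and $\dot G$, weakly in $L^2(\tau,T;H^1)$. This gives \eqref{momreg}, while \eqref{EI} and \eqref{reg} follow by lower semicontinuity.
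\end{proof}

Theorems \ref{uniq} and \ref{exist} and Proposition \ref{stab} together prove our main result.

\begin{theorem}
\label{main}
Let $\beta>\frac43$, $\gamma>1$ and $T>0$. For every $(\rho_0,\uu_0)$ satisfying \eqref{data}, problem \eqref{system}-\eqref{laws} has exactly one weak solution on $[0,T]$ in the sense of Definition \ref{defweak}. This solution is regular. For data with $\|\rho_0\|_{L^\infty}+\|\uu_0\|_{H^1}\leq L_0$, the estimates \eqref{stab1} and \eqref{stab2} hold with $C$ and $\vartheta$ depending only on $\mu,\beta,\gamma,T,L_0$.
\end{theorem}

\begin{remark}
The restriction $\beta>\frac43$ enters only through Theorem \ref{HuangLi}. Theorem \ref{main} extends to any $\beta\geq1$ and $\gamma>1$ for which the conclusion of Theorem \ref{HuangLi} holds.
\end{remark}

Rapid oscillations of the density are known to persist in viscous compressible flows (see \cite{Serre}, and \cite{BH} for density dependent viscosity in one dimension). The distance $\mathsf d$ is weak enough to treat them quantitatively.

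\begin{proposition}
\label{osc}
Let $\beta>\frac43$, $\gamma>1$, $T>0$, and let $(\varrho,\uu_0)$ satisfy \eqref{data}. For $n\geq1$, let $(\rho_n,\uu_n)$ be the solution with data $(\varrho(n\,\cdot),\uu_0)$. There exist $\vartheta>0$, a field $\uu$ and, for each locally Lipschitz $h$ on $[0,\infty)$, a function $\overline h$, such that
$$
\|\uu_n-\uu\|_{L^2(0,T;L^2)}+\|h(\rho_n)-\overline h\|_{L^\infty(0,T;H^{-1})}\leq C_h\,n^{-\vartheta},\qquad\forall\,n\geq1.
$$
\end{proposition}

\begin{proof}
Let $x$ and $s$ be independent random points of $[0,1)^2$, with laws $\d x$ and $\varrho(s)\,\d s$. The point $x_n=(\lfloor nx\rfloor+s)/n$ has density $\varrho(n\,\cdot)$. Moreover, $\varrho(nx_n)=\varrho(s)$ and $|x_n-x|\leq\sqrt2/n$. Using the law of $(x_n,x_j)$ as a plan, we find
$$
\mathsf d\big(\varrho(n\,\cdot),\varrho(j\,\cdot)\big)\leq\frac{2\sqrt2}n,\qquad\forall\,j\geq n.
$$
By Theorem \ref{main} both sequences are Cauchy, and the rate follows by letting $j\to\infty$.
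\end{proof}

\appendix

\section{On Particle Trajectories}
\label{A}

\noindent
We recall the superposition principle \cite[Lemma 8.1.2 and Theorem 8.2.1]{AGS}. Let $(\mathfrak m_t)$ be a Borel family of probability measures on $\mathbb R^n$ solving $\partial_t\mathfrak m+\dv(\ww\mathfrak m)=0$, where $\ww$ is a Borel field with $\int_0^T\!\int|\ww|^2\,\d\mathfrak m_t\,\d t<\infty$. Then $(\mathfrak m_t)$ has a narrowly continuous representative on $[0,T]$. Moreover, there is a probability measure on the absolutely continuous integral curves of $\ww$ whose time marginals are given by this representative. By an isometric embedding of $\Omega$ in $\mathbb R^4$, the same holds on $\Omega\times\mathbb R$.

\begin{lemma}
\label{lagr}
Let $(\rho,\uu)$ be a weak solution and $R>0$. Let $\chi\in C^\infty(0,\infty)$ be nondecreasing, equal to $\log r$ on $(0,2R]$ and constant for large $r$. There is a random absolutely continuous curve $(X,Y):[0,T]\to\Omega\times\mathbb R$ such that, almost surely,
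$$
X'=\uu(X,t),\qquad Y'=-\big(\rho\chi'(\rho)\dv\uu\big)(X,t),\qquad\text{for a.e. }t.
$$
For $t=0$ and for almost every $t$, $X(t)$ has law $\rho(t)\,\d x$ and $Y(t)=\chi(\rho(X(t),t))$ almost surely.
\end{lemma}

\begin{proof}
Let $\mathfrak m_t$ be the image of $\rho(t)\,\d x$ under $x\mapsto(x,\chi(\rho(x,t)))$. Given $\Phi\in C_c^\infty(\mathbb R)$, the function $h(r)=r\Phi(\chi(r))$ vanishes near $0$ and is linear for large $r$. So \eqref{ren} applies, with $\hat h(r)=-r^2\chi'(r)\Phi'(\chi(r))$. This is the continuity equation for $\mathfrak m_t$ with initial value $\mathfrak m_0$ and field
$$
\ww(x,\eta,t)=\big(\uu,-\rho\chi'(\rho)\dv\uu\big)(x,t),
$$
tested with products $\zeta(x,t)\Phi(\eta)$. By density it holds for all test functions. Since $r^3\chi'(r)^2$ is bounded,
$$
\int|\ww|^2\,\d\mathfrak m_t\leq\|\sqrt\rho\,\uu\|^2+C_\chi\|\dv\uu\|^2\in L^1(0,T).
$$
The superposition principle gives the claim. The choice of Borel representatives is immaterial, because the law of $X(t)$ is absolutely continuous.
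\end{proof}

\section{Product and Commutator Estimates}
\label{B}

\noindent
Recall that $m\geq3$, $p=2m$ and $\|\cdot\|_\ast=\|\cdot\|_{W^{-1,p}}$.

\begin{lemma}
\label{prod}
We have
\begin{align}
\label{prod1}
\|gf\|_{W^{-1,m}}&\leq C\|g\|_{H^1}\|f\|_\ast,\\
\label{prod2}
\|gf\|_\ast&\leq C\|g\|_{W^{1,3}}\|f\|_\ast.
\end{align}
\end{lemma}

\begin{proof}
We argue by duality. Since $W^{1,m'}\hookrightarrow L^{\frac{2m}{m-2}}$ and $\frac1{p'}=\frac1p+\frac1{m'}$,
$$
\|g\zeta\|_{W^{1,p'}}\leq C\|g\|_{L^p}\|\zeta\|_{W^{1,m'}}+C\|\nabla g\|\,\|\zeta\|_{L^{\frac{2m}{m-2}}}\leq C\|g\|_{H^1}\|\zeta\|_{W^{1,m'}}.
$$
This proves \eqref{prod1}. Since $p'\leq\frac65$, we also have
$$
\|g\zeta\|_{W^{1,p'}}\leq C\|g\|_{L^\infty}\|\zeta\|_{W^{1,p'}}+C\|\nabla g\|_{L^3}\|\zeta\|\leq C\|g\|_{W^{1,3}}\|\zeta\|_{W^{1,p'}},
$$
which proves \eqref{prod2}.
\end{proof}

The last lemma is an elementary case of Calder\'on's commutator estimate.

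\begin{lemma}
\label{comm}
Let $\ww\in W^{1,p}$ and $\ps=\nabla\phi$ with $\phi\in W^{2,p}$. Then
$$
\|\ww\cdot\nabla\ps-\nabla\Delta^{-1}\dv(\ww\dv\ps)\|_{L^m}\leq C\|\nabla\ww\|_{L^p}\|\ps\|_{L^p}.
$$
\end{lemma}

\begin{proof}
By density we may assume that $\ww$ and $\phi$ are smooth. As $\nabla\ps$ is symmetric,
\begin{align*}
\ww\cdot\nabla\ps&=\nabla(\ww\cdot\ps)-(\nabla\ww)^t\ps,\\
\Delta(\ww\cdot\ps)-\dv(\ww\dv\ps)&=\dv\big((\nabla\ww+(\nabla\ww)^t-\dv\ww\,I)\ps\big).
\end{align*}
Hence the expression to be estimated equals
$$
\nabla\Delta^{-1}\dv\big((\nabla\ww+(\nabla\ww)^t-\dv\ww\,I)\ps\big)-(\nabla\ww)^t\ps.
$$
The claim follows from H\"older's inequality and the boundedness of $\nabla\Delta^{-1}\dv$ on $L^m$.
\end{proof}

\end{document}
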